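\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\A{\mathcal{A}}
\def\C{\mathcal{C}}
\def\G{\mathcal{G}}
\def\K{\mathcal{K}}
\def\Q{\mathcal{Q}}
\def\R{\mathcal{R}}
\def\tT{\widetilde T}
\def\one{\mathbf{1}}
\DeclareMathOperator{\co}{co}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\let\eps=\varepsilon

\begin{document}

\title[Linear response for typical random compositions]{Linear response for typical random compositions of finitely many maps}
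\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Linear response can fail for maps which are not hyperbolic, and it is restored by noise with a smooth density. We ask whether an iid choice among \emph{finitely many} maps is enough to restore it, and we prove that typically it is. We consider $N$ local diffeomorphisms of a closed manifold, or $N$ one dimensional maps with critical points allowed, chosen with probabilities smaller than an explicit constant determined by their first derivatives. Almost every such system has finitely many ergodic stationary measures and satisfies a linear response formula for all smooth perturbations of its law. No hyperbolicity, expansion or mixing is assumed. The proof rests on a \emph{square-root bound} for the essential spectrum of the Markov operator on Sobolev spaces of arbitrarily high index. We apply our results to random perturbations of an arbitrary diffeomorphism and of the logistic family. In the latter case $32$ maps suffice.
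\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
A dynamical system has linear response if the long time averages of smooth observables are differentiable with respect to the system. This holds for uniformly hyperbolic attractors \cite{R} and for some partially hyperbolic systems \cite{D2}. It fails in a family as simple as the logistic one \cite{BBS}; see the survey \cite{Ba}. Models of real phenomena are seldom hyperbolic, but they usually contain some randomness. One would therefore like to know how much randomness is needed for linear response to hold regardless of the dynamics.

\bigskip

The known results for random systems are of two kinds. In the first, the noise has a density or is otherwise smoothing, and little is asked of the dynamics \cite{GG,HM}. In the second, initiated by Bahsoun, Ruziboev and Saussol \cite{BRS}, the law of the random map may be a finite sum of Dirac masses, and regularity has to come from the maps. They are assumed to be expanding, possibly on average or after inducing \cite{BRS,DGS,ORR}, hyperbolic \cite{DS}, or contracting on average \cite{Fu}. For more general finitely supported laws there is recent progress on conservative and nearly conservative diffeomorphisms which satisfy conditions of expansion on average \cite{BZ,BLOR,DD,DDZ}. It gives absolutely continuous stationary measures, and spectral gaps on Sobolev spaces of low index. Higher regularity is known for random walks on Lie groups under arithmetic conditions on the generators \cite{Bou,BG}.

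\bigskip

We show that neither smoothing noise nor hyperbolicity is needed for a \emph{typical} system. Take any $N$ smooth local diffeomorphisms of a closed manifold, or any $N$ smooth circle maps, and modify them, once and for all, by a $C^\infty$-small random perturbation. Compose the resulting maps in an iid fashion, with probabilities at most $p_*$. We prove that almost surely the Markov operator has discrete spectrum outside a disc of radius $\sqrt{p_*}$ times the trivial bound, on Sobolev spaces of any large index and up to an arbitrarily small loss of derivatives. If $p_*$ is below an explicit threshold, this yields linear and higher order response, for all perturbations of the law simultaneously. In particular, arbitrarily close to \emph{any} diffeomorphism there are tuples, of a size that does not depend on the closeness, which satisfy the linear response formula. Near an isometry two maps suffice. Near the logistic family $32$ maps suffice, and the stationary measure is unique. Our results concern stationary measures tested against smooth observables. The notion of typicality uses infinitely many parameters, and we do not claim that the threshold is optimal.

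\bigskip

The proof treats the Markov operator at a given frequency as a sparse random matrix. Its plan, which is to exclude `tangles' and then to exploit independent random phases, comes from the theory of random graphs \cite{Bor,Fr}; the closest model is \cite{MOP}. We exclude tangles by counting coincidences between orbits, in the spirit of \cite{KH,Ts}, with the help of Stallings foldings \cite{St}. We extract independence by a random partition, a standard decoupling device, together with Markov's inequality for polynomials, whose use for random matrices is familiar from \cite{CGTV}. Estimates in which the number of iterates depends on the frequency go back to \cite{D1}. Transfer operators with a random smooth roof function were studied in \cite{Go}.

\bigskip

Section \ref{s:setup} describes the systems and contains our main results, Theorems \ref{thm:spec} and \ref{thm:LR}. In Section \ref{s:tangle} we show that distinct orbits of a typical tuple seldom meet. In Section \ref{s:sqrt} we deduce square-root cancellation and prove Theorem \ref{thm:spec}. In Section \ref{s:LR} we prove Theorem \ref{thm:LR} and compute the response for some natural perturbations. Section \ref{s:appl} is devoted to applications. Section \ref{s:app} is an appendix with three auxiliary estimates.

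\section{Finitely generated random dynamical systems}\label{s:setup}

\subsection{Two classes of maps}
Let $M$ be a closed connected Riemannian manifold of dimension $d$. Let $f=(f_1,\dots,f_N)$, $N\ge2$, be a tuple of $C^\infty$ maps of $M$ in one of the following classes.
\begin{itemize}
\item[(I)] Each $f_i$ is a local diffeomorphism. We set $g_i=1$, $s_0=0$ and
\[
\kappa(f)=\max_i\sup_{y}\sum_{f_i(x)=y}|\det Df_i(x)|^{-1}.
\]
\item[(II)] $M$ is a circle and the $f_i$ are arbitrary. We set $g_i=f_i'$, $s_0=1$ and
\[
\kappa(f)=\max_i\sup_{y}\sum_{f_i(x)=y}|f_i'(x)|.
\]
This is finite by Lemma \ref{lem:crit}.
\end{itemize}
In both classes a change of variables gives $\int|g_i|^2|\phi\circ f_i|^2\le\kappa(f)\int|\phi|^2$, where the integrals are with respect to volume. Let $\Lambda=\max\{1,\sup_{i,x}\|Df_i(x)\|\}$. In class (I) let also $\Lambda_-=\max\{1,\sup_{i,x}\|Df_i(x)^{-1}\|\}$.

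\subsection{The Markov operator and its stationary measures}
Fix a probability vector $(p_1,\dots,p_N)$ with positive entries and let $p_*=\max_ip_i$. The iid composition of maps with law $\PP=\sum_ip_i\delta_{f_i}$ has the Markov operator
\[
P\phi=\sum_{i=1}^Np_i\,\phi\circ f_i .
\]
A probability measure $\mu$ is stationary if $\mu(P\phi)=\mu(\phi)$ for all $\phi\in C^0$. We write $H^s$ for the $L^2$-Sobolev spaces of $M$, and $\|\cdot\|$ for the norm, or the operator norm, on $L^2$. The operator $P$ is bounded on $H^s$ for all $s$ in class (I), and for $s\ge1$ in class (II); see Lemma \ref{lem:sob}. Let
\begin{equation}\label{eq:rho}
\rho_s=\begin{cases}\sqrt{p_*\kappa(f)}\;\Lambda^{s-s_0}&\text{if } s\ge s_0,\\
\sqrt{p_*\kappa(f)}\;\Lambda_-^{-s}&\text{if } s<0,\text{ in class (I)}.\end{cases}
\end{equation}

\subsection{Typical tuples}\label{ss:typical}
Fix any tuple $f^0$ in one of the two classes and a large integer $j_0$. For $j\ge j_0$ let
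\[
\ell_j=2^{-j},\qquad \delta_j=j^{-j},
\]
and let $\C_j$ be a maximal $\ell_j$-separated subset of $M$. We call its elements the \emph{cells of level $j$}, and regard cells of different levels as distinct. For $c\in\C_j$ choose a smooth function $v_c\colon M\to[0,1]$, equal to $1$ on $B(c,3\ell_j)$ and compactly supported in $B(c,4\ell_j)$, with $\|v_c\|_{C^q}\le C_q\ell_j^{-q}$ for all $q$. Choose also an orthonormal frame field $E_{i,c}(y)\colon\RR^d\to T_yM$ defined near $f_i^0(\supp v_c)$, out of a fixed finite family of local frame fields with bounded derivatives.

Let $\omega=(\omega_{i,c})$ be independent random vectors with a common $C^\infty$ density supported in the unit ball of $\RR^d$. We define
\begin{equation}\label{eq:pert}
f_i^\omega(x)=\exp_{f_i^0(x)}\Big(\sum_{j\ge j_0}\delta_j\sum_{c\in\C_j}v_c(x)\,E_{i,c}(f^0_i(x))\,\omega_{i,c}\Big).
\end{equation}
The supports of the $v_c$ of a given level have bounded overlap, so the series converges in every $C^q$. The tuples $f^\omega$ form a $C^\infty$-bounded set, which lies in any prescribed $C^\infty$ neighbourhood of $f^0$ if $j_0$ is large. In particular they belong to the class of $f^0$. On a circle or a flat torus, \eqref{eq:pert} just adds a random smooth function to $f_i^0$, as in the definition of prevalence \cite{HSY}.

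We use two evident properties. Let $c\in\C_j$ and fix all variables except $\omega_{i,c}$.
\begin{itemize}
\item[(T1)] If $x\notin B(c,4\ell_j)$, the germ of $f_i^\omega$ at $x$ does not depend on $\omega_{i,c}$.
\item[(T2)] If $x\in B(c,3\ell_j)$, the map $\omega_{i,c}\mapsto f_i^\omega(x)$ multiplies distances by at least $\delta_j/2$. The law of $f_i^\omega(x)$ has a density of $C^1$ norm at most $C\delta_j^{-d-1}$, and $g_i(x)$ does not depend on $\omega_{i,c}$.
\end{itemize}
Note that $\omega$ is not resampled along orbits. It only selects the $N$ maps.

\begin{theorem}\label{thm:spec}
For almost every $\omega$ the tuple $f=f^\omega$ has the following property. Let $s'<s$, with $s'\ge1$ in class (II). Then the resolvent
\[
\R(z)=\sum_{n\ge0}z^{-n-1}P^n\colon H^s\to H^{s'}
\]
extends meromorphically from a neighbourhood of infinity to $\{|z|>\rho_s\}$, and its principal part at each pole has finite rank.
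\end{theorem}

We prove Theorem \ref{thm:spec} in Section \ref{s:sqrt}. By Cauchy's formula it implies that, for any $\rho>\rho_s$, the operator $P^n\colon H^s\to H^{s'}$ is the sum of the contributions of finitely many poles and of an error $O(\rho^n)$.

\subsection{The perturbed random system}
Let $r\ge1$ be an integer. Our only condition on the maps is the following.

\medskip
\noindent{\bf Assumption A.} $\rho_{r+d/2}<1$. That is,
\[
p_*\,\kappa(f)\,\Lambda^{d+2r}<1\ \text{ in class (I)},\qquad p_*\,\kappa(f)\,\Lambda^{2r-1}<1\ \text{ in class (II)}.
\]

Let $\PP_\eps$ be probability measures on the space of continuous maps of $M$, with $\PP_0=\PP$. The parameter $\eps$ ranges over a neighbourhood of $0$, which may be one sided. Set $P_\eps\phi=\int\phi\circ F\,d\PP_\eps(F)$.

\medskip
\noindent{\bf Assumption B.} For every $\psi\in C^1$ the limit $\dot P\psi=\lim_{\eps\to0}(P_\eps\psi-P\psi)/\eps$ exists in $C^0$.
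\medskip

This is the counterpart of the `distributions of order one' of \cite{BRS}. It holds for a \emph{smooth deformation}, by which we mean $\PP_\eps=\sum_ip_{i,\eps}\delta_{f_{i,\eps}}$ with $p_{i,\eps}$ and $f_{i,\eps}(x)$ smooth in $(\eps,x)$.

\begin{theorem}\label{thm:LR}
For almost every $\omega$ such that $f=f^\omega$ satisfies Assumption A, the following statements hold.
\begin{enumerate}
\item There are finitely many ergodic stationary measures $\mu_a$, $a\in\A$, and their supports are disjoint. There are $C^r$ functions $h_a\ge0$ with $\sum_ah_a=1$ and $h_a=1$ on $\supp\mu_a$ such that, with $\Pi\phi=\sum_a\mu_a(\phi)h_a$, the limit
\[
R\phi=\lim_{z\downarrow1}\sum_{n\ge0}z^{-n-1}P^n(\phi-\Pi\phi)
\]
exists in $C^r$ for each $\phi\in C^\infty$. It satisfies $(I-P)R\phi=\phi-\Pi\phi$.
\item Let $\PP_\eps$ be any family satisfying Assumption B, and let $\mu_\eps$ be any stationary measure of $\PP_\eps$. Then for $\phi\in C^\infty$
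\begin{equation}\label{eq:LR}
\mu_\eps(\phi)=\sum_{a\in\A}\mu_\eps(h_a)\big[\mu_a(\phi)+\eps\,\mu_a^*(\phi)\big]+o(\eps),
\end{equation}
where $\mu_a^*(\phi)=\mu_a(\dot PR\phi)$. In particular, if $\PP$ has a unique stationary measure $\mu$, then $\partial_\eps\mu_\eps(\phi)|_{\eps=0}=\mu(\dot PR\phi)$.
\item Suppose moreover that the $\mu_\eps$ are carried by a closed set $V$ which contains $\supp\mu_a$ and meets none of the other supports. Then $\eps\mapsto\mu_\eps(\phi)$ is differentiable at $0$. For a smooth deformation it has a Taylor expansion of order $r$ at $0$.
\item In class (I) each $\mu_a$ has a density in $L^2$. The density is in $H^\sigma$ for every $\sigma>0$ such that $p_*\kappa(f)\Lambda_-^{2\sigma}<1$.
\end{enumerate}
\end{theorem}

\begin{remark}
The exceptional set of $\omega$ is that of Theorem \ref{thm:spec}. It depends neither on the perturbation nor on the observable. The weights $\mu_\eps(h_a)$ in \eqref{eq:LR} are needed because $\mu_\eps$ is arbitrary, and because a perturbation may connect two supports. If every $f_i$ maps $V$ into its interior, then any small smooth deformation has stationary measures carried by $V$. We do not prove that every support has such a neighbourhood.
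\end{remark}

\section{Coincidences between orbits of a typical tuple}\label{s:tangle}
In this section $f=f^\omega$, the integer $m$ is large, and all constants are uniform in $\omega$. Let
\[
\lambda=e^{-m^2},\qquad \tau_*=\exp\big(-e^{(\log m)^4}\big),\qquad \co_i(x)=\min_{|v|=1}|Df_i(x)v| .
\]
A \emph{chain} with word $w=w_1\dots w_n$, $n\ge1$, is a sequence $x_0,\dots,x_n$ such that
\[
\dist(f_{w_s}(x_{s-1}),x_s)\le\tau_*\quad\text{and}\quad\co_{w_s}(x_{s-1})\ge2\lambda\qquad(1\le s\le n).
\]
It is closed if $x_n=x_0$.

\begin{proposition}\label{pro:thin}
Give arbitrary values to the variables of level greater than $e^{(\log m)^4}$. With probability at least $1-e^{-m}$ in the other variables, the following holds for all $x,y\in M$ and $1\le n\le m$.
\begin{itemize}
\item[(a)] At most two words of length $n$ are words of chains from $x$ to $y$.
\item[(b)] At most one word of length $n$ is the word of a chain which starts at $x$ and ends on some closed chain of length at most $m$.
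\end{itemize}
\end{proposition}

It will be essential that $\log\log(1/\tau_*)=o(m)$. Separating the points of an orbit one pair at a time would use about $m$ successive scales, which is too many. Lemma \ref{lem:collapse} below achieves the separation we need with $O(\log^2m)$ scales.

\subsection{Graphs and folding}
Our graphs are finite and connected, and may have loops and multiple edges. Each edge has a tail, a head and a label in $\{1,\dots,N\}$. Paths may cross edges in either direction, unless they are called directed. A \emph{cycle} is an embedded circle. The \emph{rank} is the rank of the fundamental group, that is, the number of edges minus the number of vertices plus one.

A \emph{realisation with error $\tau$} assigns to each vertex $v$ a point $x_v\in M$, so that each edge $v\to v'$ with label $i$ satisfies $\dist(f_i(x_v),x_{v'})\le\tau$ and $\co_i(x_v)\ge\lambda$. By Taylor's formula, for such an edge and for $y,y'$ within $\lambda^2$ of $x_v$,
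\begin{equation}\label{eq:bilip}
\tfrac\lambda2\dist(y,y')\le\dist(f_i(y),f_i(y'))\le C\dist(y,y').
\end{equation}
Two distinct edges with the same label are \emph{foldable} if they have the same tail, or if they have the same head and the points of their tails are within $\lambda^2$ of each other. To \emph{fold} them is to identify the two edges, their tails and their heads, keeping one of the two points whenever two vertices are merged. By \eqref{eq:bilip} this moves points by at most $4\tau/\lambda$, and the new error is at most $\lambda^{-2}\tau$. A realised graph is \emph{folded} if it has no foldable edges. Our graphs have at most $6m$ edges. They can therefore be folded completely at the cost of a factor $\lambda^{-12m}$ in the error.

A \emph{tangle of size $S$} is a folded realised graph of rank at least two, in which some closed path of length at most $S$ crosses every edge. Let
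\[
Q=\lceil(\log m)^{5/2}\rceil,\qquad \tau_q=\exp(-m^{2q+4})\quad(0\le q\le Q).
\]
Then $\lambda^{-12m}\tau_*\le\tau_Q$. For $1\le q\le Q$, a vertex is \emph{$q$-isolated} if its point is at distance more than $\tau_{q-1}^2$ from the points of all other vertices. A tangle is \emph{$q$-separated} if it has size $6m$ and error $\tau_q$, and each of its cycles contains a $q$-isolated vertex.

\begin{proof}[Proof of Proposition \ref{pro:thin}]
Suppose that (a) fails. Join two vertices by three directed paths, realised by chains from $x$ to $y$ with distinct words, and fold. Folding only merges vertices which are at the same position along these paths. Hence each path still crosses each edge at most once. The three paths have different words, so they define distinct $0$--$1$ vectors $\gamma_1,\gamma_2,\gamma_3$ indexed by the edges. The homology classes $\gamma_1-\gamma_2$ and $\gamma_1-\gamma_3$ are independent, since three distinct $0$--$1$ vectors are never collinear. Thus the rank is at least two.

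Suppose that (b) fails, with words $w\ne w'$. Take two directed paths with these words from a common vertex, attach the corresponding closed chain at the end of each, and fold. Every vertex has an outgoing edge. If the rank were at most one, every vertex would have exactly one outgoing edge, and this would force $w=w'$.

In both cases we obtain a tangle of size $6m$ and error $\tau_Q$, whose edges satisfy $\co_i(x_v)\ge\frac32\lambda$. By Lemma \ref{lem:collapse} below there is a $q$-separated tangle for some $q$. By Lemma \ref{lem:sep} below this has probability at most $\sum_q\tau_q^{1/2}\le e^{-m}$.
\end{proof}

\subsection{Separated tangles}
\begin{lemma}\label{lem:sep}
For $1\le q\le Q$, a $q$-separated tangle exists with probability at most $\tau_q^{1/2}$, whatever the values of the variables of level greater than $e^{(\log m)^4}$.
\end{lemma}
\begin{proof}
Choose $j$ with $\tau_{q-1}^3\le\ell_j<2\tau_{q-1}^3$. Then $j_0\le j\le Cm^{2q+2}\le e^{(\log m)^4}$. Each of $\ell_j^{m}$, $\delta_j$ and $\lambda^m$ is $\tau_q^{o(1)}$ as $m\to\infty$, uniformly in $q$.

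Consider a $q$-separated tangle. The edges with no isolated endpoint contain no cycle, so they lie in a spanning tree. There are at least two edges $e_1,e_2$ outside this tree, and each has an isolated endpoint. We claim that the tail of $e_k$ is at distance more than $10\ell_j$ from the tail of any other edge $e$ with the same label. Otherwise both the tails and the heads of $e$ and $e_k$ would be within $C\ell_j<\tau_{q-1}^2$ of each other. The two edges would then share the isolated endpoint, and would be foldable.

We record the labelled graph, the tree, the edges $e_1,e_2$, and for each vertex $v$ a cell $c_v\in\C_j$ within $\ell_j$ of $x_v$. For one vertex $v_0$ we also record a point, within $\tau_q$ of $x_{v_0}$, of a fixed net of cardinality $O(\tau_q^{-d})$. The number of possible records is at most
\[
e^{O(m\log m)}(C\ell_j^{-d})^{6m}\tau_q^{-d}=\tau_q^{-d-o(1)}.
\]

Fix a record. Let $\omega_k$ be the variable indexed by the label of $e_k$ and the cell of its tail. By the claim, $\omega_1$ and $\omega_2$ are different variables. By the claim and (T1), $\omega_k$ does not affect the image of the tail of any edge other than $e_k$. Fix all the other variables.

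Suppose that $(\omega_1,\omega_2)$ and $(\omega_1',\omega_2')$ both admit $q$-separated tangles with this record, with points $x_v$ and $x'_v$. Then $\dist(x_v,x_v')\le2\ell_j$ for all $v$, and $\dist(x_{v_0},x'_{v_0})\le2\tau_q$. We apply \eqref{eq:bilip} along the tree, forwards or backwards, and get $\dist(x_v,x_v')\le\tau_q^{1-o(1)}$ for all $v$. Now (T2), applied at the tail of $e_k$, gives $|\omega_k-\omega_k'|\le\tau_q^{1-o(1)}$ for $k=1,2$. So the record occurs with probability at most $\tau_q^{2d-o(1)}$. Summing over records gives the bound $\tau_q^{d-o(1)}$.
\end{proof}

\begin{lemma}\label{lem:collapse}
Suppose there is a tangle of size $6m$ and error $\tau_Q$ whose edges satisfy $\co_i(x_v)\ge\frac32\lambda$. Then there is a $q$-separated tangle for some $1\le q\le Q$.
\end{lemma}
\begin{proof}
Suppose not. Then a tangle $\Gamma$ of size at most $6m$ and error $\tau_q$, $q\ge1$, has a cycle $O$ without $q$-isolated vertices. Merge each vertex of $O$ with some other vertex within distance $\tau_{q-1}^2$, and fold. We call this a \emph{collapse} of $O$, and write $\pi\colon\Gamma\to\Gamma'$ for the quotient map. The new error and the displacement of points are at most $Cm\lambda^{-12m}\tau_{q-1}^2\le\tau_{q-1}$. The total displacement in successive collapses is at most $2\tau_0$, so the condition $\co_i\ge\lambda$ persists.

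The map $\pi$ is an immersion. Indeed, two edges leaving a vertex of $\Gamma$ have different labels. Two edges entering a vertex have different labels, or have tails more than $\lambda^2$ apart, which are not merged. We recall from \cite{St} that an immersion maps paths without backtracking to paths without backtracking, that it is injective on fundamental groups, and that a path has at most one lift with a given starting point. In particular $\Gamma'$ is a tangle of the same size.

We start with the given tangle and $S=6m$. Whenever the current tangle has a subgraph which is a tangle of size $5S/6$, we pass to this subgraph and replace $S$ by $5S/6$. Otherwise we collapse. The first operation occurs $O(\log m)$ times, because a tangle has at least two edges. We shall show that there are $O(\log m)$ collapses in a row. This contradicts the fact that $Q$ collapses are possible.

We may consider only those collapses $\Gamma\to\Gamma'$ for which the first operation applies to neither graph. Both graphs then have the following property:
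\begin{itemize}
\item[$(*)$] two closed paths at the same vertex, of total length at most $5S/6$, commute in the fundamental group.
\end{itemize}
Call a cycle \emph{short} if its length is at most $L=S/12$. The collapse of a cycle which is not short removes more than $S/24$ vertices. This happens fewer than $24$ times.

Distinct cycles are independent in homology. If two short cycles $O_1,O_2$ were joined by a path $\gamma$ of length at most $S/3$, then $O_1$ and $\gamma O_2\gamma^{-1}$ would contradict $(*)$. Hence short cycles are disjoint. There are at most two of them, since all vertices lie on a closed path of length at most $S$.

Let $O$ be any short cycle of $\Gamma$, and suppose that $\pi(v)=\pi(v')$ with $v\in O$ and $v'\ne v$. We claim that
\begin{equation}\label{eq:root}
v'\in O,\qquad\text{and $\pi(O)$ has at most $|O|/2$ edges.}
\end{equation}
View $O$ as a closed path at $v$, and let $\gamma$ be a shortest path from $v$ to $v'$. Then $|\gamma|\le S/2$, so the closed paths $\pi O$ and $\pi\gamma$ commute by $(*)$. The path $\pi O$ is cyclically reduced. Write it as $z^k$, $k\ge1$, where the closed path $z$ is not a proper power. Its centraliser is generated by $z$. As $\pi\gamma$ has no backtracking, it equals $z^l$ as a path, for some $l\neq0$. By uniqueness of lifts, $\gamma$ is an initial segment of $O^{l}$. Thus $v'\in O$. Moreover $k\ge2$, because otherwise $\gamma=O^l$ would be closed. This proves \eqref{eq:root}.

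By \eqref{eq:root}, distinct short cycles have disjoint images. The image of a short cycle contains a cycle, which is again short. Therefore the product of $|O|/L$ over all short cycles $O$ does not increase in a collapse, and it is at least halved when a short cycle is collapsed. The product lies in $[m^{-2},1]$. Hence short cycles are collapsed at most $2\log_2m$ times.
\end{proof}

\section{Square-root cancellation at high frequencies}\label{s:sqrt}
Let $\Delta_M\ge0$ be the Laplacian. For integers $t\ge0$ let $D_t$ be the spectral projection of $(1+\Delta_M)^{1/2}$ onto $[2^t,2^{t+1})$. Its rank is $O(2^{dt})$.

\begin{proposition}\label{pro:key}
Almost surely the following holds. For every $\rho>\sqrt{p_*\kappa(f^\omega)}$ there is an integer $k\geq 2$ such that, with $m_t=k\lceil(\log t)^2\rceil$,
\[
\|P^{m_t}D_t\|_{H^{s_0}\to H^{s_0}}\le\rho^{m_t}\qquad\text{for all large }t.
\]
\end{proposition}

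\begin{proof}[Proof of Theorem \ref{thm:spec}]
Let $s\ge s_0$, let $q>s$ be an integer, and put $\theta=(s-s_0)/(q-s_0)$. We use the inequality $\|\cdot\|_{H^s}\le\|\cdot\|_{H^{s_0}}^{1-\theta}\|\cdot\|_{H^q}^\theta$, and the fact that the $H^\sigma$ norm is comparable to $2^{t\sigma}\|\cdot\|$ on the range of $D_t$. Proposition \ref{pro:key} and Lemma \ref{lem:sob} give
\[
\|P^{m_t}D_t\|_{H^s\to H^s}\le C\big(\rho^{1-\theta}(C_0\Lambda^q)^\theta\big)^{m_t}.
\]
The bracket tends to $\rho\Lambda^{s-s_0}$ as $q\to\infty$. For $s<0$ in class (I) we interpolate in the same way between $L^2$ and $H^{-q}$. Thus, for any $\rho'>\rho_s$, we can choose $k$ so that $\|P^{m_t}D_t\|_{H^s\to H^s}\le C(\rho')^{m_t}$ for all $t$, where we set $m_0=m_1=1$. Define
\[
\Q(z)=\sum_{t\ge0}\sum_{n=0}^{m_t-1}z^{-n-1}P^nD_t,\qquad \K(z)=\sum_{t\ge0}z^{-m_t}P^{m_t}D_t .
\]
We have $\|P^nD_t\|_{H^s\to H^{s'}}\le C^{n+1}2^{-(s-s')t}$ and $m_t=o(t)$. So $\Q(z)\colon H^s\to H^{s'}$ is holomorphic for $z\ne0$. Since $m_t/\log t\to\infty$, the second series converges in norm for $|z|>\rho'$. It defines a holomorphic family of compact operators on $H^s$, which vanishes at infinity. Telescoping gives
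\[
(z-P)\Q(z)=I-\K(z).
\]
Hence $\R(z)=\Q(z)(I-\K(z))^{-1}$ for large $|z|$. By the analytic Fredholm theorem, the right hand side is meromorphic on $\{|z|>\rho'\}$ and has principal parts of finite rank.
\end{proof}

We prove Proposition \ref{pro:key} in a series of lemmas.

\subsection{Choice of scales}
Fix an integer $k\ge2$ and a number $\kappa>0$. Constants may depend on both. For large $t$ let
\[
n=\lceil(\log t)^2\rceil,\quad m=kn,\quad \lambda=e^{-m^2},\quad j=\lceil\sqrt t\,\rceil,\quad \ell=\ell_j .
\]
As $e^{(\log m)^4}=t^{o(1)}$, we have
\begin{equation}\label{eq:scales}
j>e^{(\log m)^4},\qquad \ell\le\tau_*^2,\qquad \delta_j^{-1}(\lambda\ell)^{-m}=2^{o(t)}.
\end{equation}
From now on all cells are of level $j$, and $B_c=B(c,5\ell)$. These balls have bounded overlap. Let $\bar f$ be the tuple obtained by setting the variables of level $j$ to zero. It is within $\ell$ of $f=f^\omega$ in $C^2$.

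Let $T\phi=\sum_ip_ig_i\,\phi\circ f_i$. Thus $T=P$ in class (I), and $(P\phi)'=T(\phi')$ in class (II). In class (II) we cut out the critical points. Fix a smooth function $\zeta\colon\RR\to[0,1]$, equal to $0$ on $[-3,3]$ and to $1$ outside $[-4,4]$, and put $\tilde g_i=f_i'\,\zeta(f_i'/\lambda)$. In class (I) put $\tilde g_i=1$. Let
\[
\tT\phi=\sum_ip_i\,\tilde g_i\,\phi\circ f_i .
\]
For a word $w=w_1\dots w_b$ write $f_w=f_{w_b}\circ\dots\circ f_{w_1}$ and $p_w=\prod_sp_{w_s}$. Let $\tilde g_w(x)$ be the product of the weights $\tilde g_{w_s}$ along the orbit of $x$. The orbit is \emph{regular} if $\tilde g_w(x)\neq0$. Each step of a regular orbit satisfies $\co_i\ge3\lambda$. Consequently a regular orbit is a chain for $\bar f$, and it remains one if its endpoints are moved by at most $10\ell$.

Let $\G_t$ be the event that $\bar f$ satisfies (a) and (b) of Proposition \ref{pro:thin} and that, for all values of the variables of level $j$,
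\begin{equation}\label{eq:kappa}
\int|\tilde g_i|^2|\phi\circ f_i|^2\le\kappa\int|\phi|^2\qquad(\phi\in L^2,\ 1\le i\le N).
\end{equation}
This event involves only the other levels. Until Subsection \ref{ss:end} we fix those levels so that $\G_t$ holds, and $\EE$ denotes expectation over level $j$.

Call a cell $c$ \emph{bad} if, for some values of the variables of level $j$, there is a regular orbit of length between $1$ and $m$ which starts and ends in $B_c$. The other cells are \emph{good}. Let $Z$ be the union of the balls $B_c$ over bad cells.

\begin{lemma}\label{lem:local}
Let $B$ be a product of $b\le m$ operators of the form $u\tT$, where the $u$ are functions with $|u|\le1$. Let $c,c'$ be cells and let $Y$ be $B_c$ or $Z$. Then, for all values of the variables of level $j$,
\begin{align*}
\|B\|^2&\le\kappa^{b},&\|B\one_Y\|^2&\le2(p_*\kappa)^{b},\\
\|\one_{B_{c'}}B\|^2&\le2(p_*\kappa)^{b},&\|\one_{B_{c'}}B\one_{B_c}\|^2&\le4(p_*^2\kappa)^{b}.
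\end{align*}
\end{lemma}
\begin{proof}
Put $\phi_w=|\tilde g_w\cdot\phi\circ f_w|$. Then $|B\phi|\le\sum_{|w|=b}p_w\phi_w$, and $\|\phi_w\|^2\le\kappa^b\|\phi\|^2$ by \eqref{eq:kappa}. By (a) and (b), at most two words give a regular orbit from a given point to $Y$. Hence
\[
|B\phi|^2\le\sum_wp_w\phi_w^2,\qquad |B\one_Y\phi|^2\le2\sum_wp_w^2\phi_w^2 .
\]
Integration over $M$ gives the first two bounds. Let $Y_w$ be the set of endpoints of the regular orbits with word $w$ which start in $B_{c'}$. By (a), each point lies in at most two of the sets $Y_w$. Therefore
\[
\sum_w\int_{B_{c'}}\phi_w^2\le\kappa^b\sum_w\int_{Y_w}|\phi|^2\le2\kappa^b\|\phi\|^2 .
\]
Integration of the same two inequalities over $B_{c'}$ gives the other bounds.
\end{proof}

\subsection{Decoupling}
Choose a smooth partition of unity $(\chi_c)$ with $\supp\chi_c\subset B(c,2\ell)$. Choose smooth functions $u_c\colon M\to[0,1]$, equal to $0$ on $B(c,4\ell)$ and to $1$ outside $B_c$. All these functions may be taken with gradients $O(1/\ell)$. Let $\chi$ be the sum of the $\chi_c$ over good cells, so that $1-\chi$ vanishes outside $Z$. For $0\le h<k$ let
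\[
A_h=\tT^n(\chi\tT^n)^hD_t .
\]
The factors of $A_h$ all depend on the same variables. We now separate them.

A \emph{colouring} $\sigma$ assigns to each good cell a colour in $\{0,1,\dots,h\}$. Let $\Sigma$ be the set of cells of nonzero colour, and put
\[
U=\prod_{c\in\Sigma}u_c,\qquad U_c=\chi_c\prod_{c'\in\Sigma\setminus\{c\}}u_{c'},\qquad B=(U\tT)^{n-1},\qquad X_l=\sum_{\sigma(c)=l}U_c\tT .
\]
Define
\[
G_0=BD_t,\qquad G_l=BX_lG_{l-1}\quad(1\le l\le h),\qquad A^\sigma=U\tT G_h .
\]
By (T1), $B$ does not depend on the variables of the cells in $\Sigma$. For $c\in\Sigma$, the only ones among them on which $U_c\tT$ depends are those of $c$. In particular $G_{l-1}$ does not depend on the variables of colour $l$.

\begin{lemma}\label{lem:dec}
$\EE\|A_h\|\le Cm^{2k}\max_\sigma\EE\|A^\sigma\|$.
\end{lemma}
\begin{proof}
For $\theta\in[0,1]$, colour the good cells independently, giving each nonzero colour probability $\theta/k$. Let $A(\theta)$ be the average of $A^\sigma$ over colourings. We claim that $A(\theta)$ is a polynomial in $\theta$ of degree at most $Cm$, in which the coefficient of $\theta^h$ is $k^{-h}A_h$.

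Expand $A^\sigma\phi(x)$ and $A_h\phi(x)$ as sums over the regular orbits $x=x_0,x_1,\dots$ of length $(h+1)n$. Put $s_l=(h+1-l)n$. Apart from common factors, an orbit has the weight $\prod_{l=1}^h\chi(x_{s_l})$ in $A_h$. In $A^\sigma$ it has the weight
\[
\prod_{s\notin\{s_1,\dots,s_h\}}U(x_s)\cdot\prod_{l=1}^h\sum_{\sigma(c)=l}U_c(x_{s_l}),
\]
where $0\le s<(h+1)n$. This weight involves only the colours of the cells $c$ for which $B_c$ meets the orbit. There are at most $Cm$ of them, which bounds the degree. The weight vanishes unless each of the colours $1,\dots,h$ occurs among these cells. Hence the coefficient of $\theta^h$ in its average comes from the colourings in which each occurs exactly once. It equals
\[
k^{-h}\sum_{c_1,\dots,c_h}\ \prod_{l=1}^h\Big(\chi_{c_l}(x_{s_l})\prod_{s\ne s_l}u_{c_l}(x_s)\Big),
\]
where the sum is over distinct good cells. A regular orbit visits the ball of a good cell at most once. So if all the $\chi_{c_l}(x_{s_l})$ are nonzero, then all the factors $u_{c_l}(x_s)$ equal $1$, and the $c_l$ are automatically distinct. The sum is therefore $\prod_l\chi(x_{s_l})$, as claimed.

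Markov's inequality states that $\sup_{[0,1]}|F'|\le2(\deg F)^2\sup_{[0,1]}|F|$ for every polynomial $F$. We iterate it and apply the Hahn--Banach theorem. This gives a signed measure $\nu$ on $[0,1]$, of total variation at most $Cm^{2k}$, such that $\int F\,d\nu$ is the coefficient of $\theta^h$ in $F$ whenever $\deg F\le Cm$. Thus $A_h=k^h\int A(\theta)\,d\nu(\theta)$. The measure $\nu$ and the set of good cells do not depend on the variables of level $j$, and the lemma follows.
\end{proof}

\subsection{Concentration}
Let $\xi=\kappa^{n/2}$ and $\eta=p_*^{n/2}$.

\begin{lemma}\label{lem:conc}
For every colouring $\sigma$ we have $\EE\|A^\sigma\|\le Ct^{h/2}\xi^{h+1}\eta^h$.
\end{lemma}
\begin{proof}
Let
\[
\alpha_l=\big(\EE\|G_l\|^t\big)^{1/t},\qquad \beta_l=\big(\EE\max_{c\in\C_j}\|\one_{B_c}G_l\|^t\big)^{1/t}.
\]
By Lemma \ref{lem:local}, $\alpha_0\le C\xi$ and $\beta_0\le C\xi\eta$. Let $l\ge1$, let $G=G_{l-1}$, and let $F$ be either $B$ or $\one_{B_{c'}}B$ for some cell $c'$. Fix all variables except those of colour $l$. Then $F$ and $G$ are fixed, and
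\[
FX_lG=\sum_{\sigma(c)=l}W_c,\qquad W_c=FU_c\tT G,
\]
is a sum of independent operators defined on the range of $D_t$.

We first bound the mean of this sum. By (T2), the conditional mean of $X_l$ maps $H^{-1}$ to $L^\infty$ with norm at most $C\delta_j^{-d-1}$. Each factor $u\tT$ of $G$ has the adjoint
\[
(u\tT)^*\psi(y)=\sum_ip_i\sum_{f_i(x)=y}\frac{(u\tilde g_i\psi)(x)}{|\det Df_i(x)|}.
\]
Here $|\nabla u|\le C/\ell$, and only points with $\co_i(x)\ge3\lambda$ contribute. By \eqref{eq:bilip} there are at most $\lambda^{-C}$ such points for each $y$. Differentiation shows that the adjoint has norm at most $(\lambda\ell)^{-C}$ on $H^1$. So $u\tT$ has norm at most $(\lambda\ell)^{-C}$ on $H^{-1}$, and $\|G\|_{L^2\to H^{-1}}\le(\lambda\ell)^{-Cm}2^{-t}$. By \eqref{eq:scales}, the conditional mean of $FX_lG$ has norm at most $2^{-t/2}$.

Next we bound the two variances. The bounded overlap of the balls $B_c$ gives
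\begin{align*}
\sum_c\|W_c\phi\|^2&\le C\max_c\|F\one_{B_c}\|^2\,\|G\|^2\|\phi\|^2,\\
\Big\|\sum_cW_c\phi_c\Big\|^2&\le C\|F\|^2\max_c\|\one_{B_c}\tT G\|^2\sum_c\|\phi_c\|^2 .
\end{align*}
Each set $f_i(B_c)$ is covered by a bounded number of the balls $B_{c''}$. Hence $\max_c\|\one_{B_c}\tT G\|\le C\max_c\|\one_{B_c}G\|$. It follows that Lemma \ref{lem:NCK} applies with
\[
v=C\Big(\max_c\|F\one_{B_c}\|\,\|G\|+\|F\|\max_c\|\one_{B_c}G\|\Big),
\]
and the logarithm which appears there is $O(t)$.

We insert the bounds of Lemma \ref{lem:local} and integrate over the other variables. There are at most $2^t$ cells, so the maximum over $c'$ costs a factor of at most $2$ in the $L^t$ norm. We obtain
\begin{align*}
\alpha_l&\le C\sqrt t\,\xi\,(\eta\alpha_{l-1}+\beta_{l-1})+C2^{-t/2},\\
\beta_l&\le C\sqrt t\,\xi\eta\,(\eta\alpha_{l-1}+\beta_{l-1})+C2^{-t/2}.
\end{align*}
The terms $2^{-t/2}$ are negligible because $\xi,\eta\ge e^{-Cn}$. By induction, both $\alpha_l$ and $\beta_l/\eta$ are at most $Ct^{l/2}\xi^{l+1}\eta^l$. Finally $\EE\|A^\sigma\|\le\sqrt\kappa\,\alpha_h$.
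\end{proof}

\subsection{Proof of Proposition \ref{pro:key}}\label{ss:end}
From $\tT^nA_h=A_{h+1}+\tT^n(1-\chi)A_h$ we get
\[
\tT^mD_t=A_{k-1}+\sum_{h=0}^{k-2}\tT^{(k-1-h)n}(1-\chi)A_h .
\]
Lemma \ref{lem:local} with $Y=Z$ gives $\|\tT^{(k-1-h)n}(1-\chi)\|\le\sqrt2\,(\xi\eta)^{k-1-h}$. By Lemmas \ref{lem:dec} and \ref{lem:conc}, on the event $\G_t$,
\[
\EE\|\tT^mD_t\|\le Ct^k\xi^k\eta^{k-1}.
\]
Chebyshev's inequality and the Borel--Cantelli lemma now show that almost surely, for all large $t$ such that $\G_t$ holds,
\begin{equation}\label{eq:final}
\|\tT^mD_t\|\le t^{k+2}\xi^k\eta^{k-1}=\Big(\kappa^{1/2}p_*^{\frac{k-1}{2k}}+o(1)\Big)^m .
\end{equation}

We check that, for almost every $\omega$ with $\kappa(f^\omega)<\kappa$, the event $\G_t$ holds for all large $t$. For (a) and (b) this follows from Proposition \ref{pro:thin} and \eqref{eq:scales}, since $\sum_te^{-m_t}<\infty$. In class (I), \eqref{eq:kappa} follows from the $C^1$-continuity of $\kappa(\cdot)$. In class (II), let $\hat f_i$ be within $2\ell$ of $f_i^\omega$ in $C^2$. The points $x$ with $\hat f_i(x)=y$ and $|\hat f_i'(x)|\ge3\lambda$ are $\lambda^2$-separated. Within $C\ell/\lambda$ of each of them lies a preimage $x'$ of $y$ under $f^\omega_i$, and $|\hat f_i'(x)|\le(1+o(1))|(f^\omega_i)'(x')|$. These preimages are distinct, and \eqref{eq:kappa} follows.

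We take a set of full measure on which all this holds for every $k$ and every rational $\kappa$. Given $\rho$, we choose $\kappa>\kappa(f^\omega)$ and $k$ with $\kappa^{1/2}p_*^{(k-1)/2k}<\rho$. In class (I), \eqref{eq:final} is then the required bound.

In class (II), Lemma \ref{lem:crit} gives $\|T-\tT\|\le C\lambda^{1/4}$, and so $\|T^m-\tT^m\|\le C^me^{-m^2/4}$. For $\phi$ in the range of $D_t$ we have $(P^m\phi)'=T^mD_t\phi'$ and $\|P^m\phi\|_\infty\le\|\phi\|_\infty\le C2^{-t/2}\|\phi\|_{H^1}$. Together with \eqref{eq:final}, this gives the required bound on $H^1$.\qed

\section{The linear response formula}\label{s:LR}

\subsection{Proof of Theorem \ref{thm:LR}}
The perturbed systems need not be typical, so we have no spectral information on them. It is enough, however, to solve the Poisson equation in $C^1$ for the unperturbed system. The use of this equation is classical; compare \cite{HM}.

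Let $f$ satisfy Assumption A and the conclusion of Theorem \ref{thm:spec}. Choose $s>r+d/2$ with $\rho_s<1$. Let $1+d/2<\sigma'<\sigma\le s$. Since $\rho_\sigma<1$, the resolvent $\R(z)\colon H^\sigma\to H^{\sigma'}$ is meromorphic near $\{|z|\ge1\}$. For $|z|>1$ its defining series converges in $C^0$, and $\|\R(z)\phi\|_\infty\le\|\phi\|_\infty/(|z|-1)$. So there are no poles in $\{|z|>1\}$, and the pole at $1$ is simple:
\[
\R(z)=\frac{\Pi}{z-1}+R+O(z-1).
\]
Here $\Pi$ and $R$ are bounded from $H^\sigma$ to $H^{\sigma'}$. The identity $(z-P)\R(z)=I$ gives
\begin{equation}\label{eq:poisson}
P\Pi=\Pi,\qquad (I-P)R=I-\Pi .
\end{equation}

\emph{Proof of (1).} The operator $\Pi=\lim_{z\downarrow1}(z-1)\R(z)$ is positive, has finite rank, and satisfies $\Pi1=1$ and $\Pi P=\Pi$. It extends to $C^0$ by continuity. Every stationary measure satisfies $\mu=\mu\circ\Pi$, so the stationary measures span a finite dimensional space. Distinct ergodic ones are mutually singular. Hence there are finitely many of them.

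For each $x$, the functional $\phi\mapsto\Pi\phi(x)$ is a stationary probability measure. It is thus a convex combination $\sum_ah_a(x)\mu_a$. Choosing a smooth $\phi$ with $\mu_b(\phi)=\delta_{ab}$ for all $b$, we see that $h_a=\Pi\phi\in C^r$. The identity $\mu_a=\mu_a\circ\Pi$ gives $\mu_a(h_a)=1$. Hence $h_a=1$ on $\supp\mu_a$, and the supports are disjoint. The assertions about $R$ follow on taking $\sigma'>r+d/2$.

\emph{Proof of (2).} By Assumption B, every weak limit point of $\mu_\eps$ as $\eps\to0$ is stationary for $\PP$. Therefore $\mu_\eps(\psi)-\mu_\eps(\Pi\psi)\to0$ for every $\psi\in C^0$. By \eqref{eq:poisson} and the stationarity of $\mu_\eps$,
\begin{equation}\label{eq:id}
\mu_\eps(\phi)=\mu_\eps(\Pi\phi)+\mu_\eps\big((P_\eps-P)R\phi\big).
\end{equation}
Since $R\phi\in C^1$, the last term equals $\eps\mu_\eps(\dot PR\phi)+o(\eps)=\eps\mu_\eps(\Pi\dot PR\phi)+o(\eps)$. This is \eqref{eq:LR}.

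\emph{Proof of (3).} The only stationary measure of $\PP$ carried by $V$ is $\mu_a$, so $\mu_\eps\to\mu_a$ weakly. For $b\ne a$ choose a smooth function $\vartheta_b$, equal to $1$ on $\supp\mu_b$ and to $0$ on $V$ and on the other supports. Set
\[
\phi^V=\phi+\sum_{b\ne a}\big(\mu_a(\phi)-\mu_b(\phi)\big)\vartheta_b .
\]
Then $\phi^V=\phi$ on $V$ and $\Pi\phi^V=\mu_a(\phi)$. Hence \eqref{eq:id} gives
\begin{equation}\label{eq:idV}
\mu_\eps(\phi)=\mu_a(\phi)+\mu_\eps\big((P_\eps-P)\psi\big),\qquad\psi=R\phi^V .
\end{equation}
It follows that $\partial_\eps\mu_\eps(\phi)|_{\eps=0}=\mu_a^*(\phi^V)$.

Now consider a smooth deformation. For continuous $\phi$, the function $\mu_\eps(\phi)$ has an expansion of order $0$. We show by induction on $1\le q\le r$ that it has an expansion of order $q$ whenever $\phi\in H^\sigma$ for some $\sigma\in(q+d/2,s]$. In this case $\psi\in H^{\sigma'}\subset C^q$ for some $\sigma'>q+d/2$. Taylor's formula gives
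\[
(P_\eps-P)\psi=\sum_{l=1}^q\eps^l\psi_l+o(\eps^q)\quad\text{in }C^0 .
\]
Each $\psi_l$ is a sum of derivatives of $\psi$ of order at most $l$, composed with the $f_i$ and multiplied by smooth functions. So $\psi_q\in C^0$, and $\psi_l\in H^{\sigma'-l}$ for $l<q$. By induction $\mu_\eps(\psi_l)$ has an expansion of order $q-l$, and \eqref{eq:idV} completes the step.

\emph{Proof of (4).} Let $\sigma\ge0$ satisfy $\rho_{-\sigma}<1$. By Assumption A this includes $\sigma=0$. The resolvent from $H^{-\sigma}$ to $H^{-\sigma-1}$ is meromorphic near $\{|z|\ge1\}$. By uniqueness of analytic continuation, its residue at $1$ agrees with $\Pi$ on smooth functions. The $h_a$ are linearly independent, so each $\mu_a$ extends to a bounded functional on $H^{-\sigma}$. That is, $\mu_a\in H^\sigma$.\qed

\subsection{Natural families of perturbations}
Suppose for simplicity that the stationary measure $\mu$ is unique. Since $\dot P1=0$, the response is
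\begin{equation}\label{eq:explicit}
\partial_\eps\mu_\eps(\phi)|_{\eps=0}=\lim_{z\uparrow1}\sum_{n\ge0}z^n\int\dot P(P^n\phi)\,d\mu .
\end{equation}
This is the dual form of the formula $h^*=(I-L_\PP)^{-1}\partial_\eps L_{\PP_\eps}h|_{\eps=0}$ of \cite{BRS}. The following families satisfy Assumption B.
\begin{enumerate}
\item For a smooth deformation,
\[
\dot P\psi(x)=\sum_i\Big[\partial_\eps p_{i,\eps}\,\psi(f_i(x))+p_i\,d\psi_{f_i(x)}\big(\partial_\eps f_{i,\eps}(x)\big)\Big]_{\eps=0}.
\]
When the $p_i$ are constant, \eqref{eq:explicit} is Ruelle's formula \cite{R}, averaged over the random compositions.
\item Let $\PP_\eps=(1-\eps)\PP+\eps\PP'$, $\eps\ge0$, where $\PP'$ is any law on continuous maps. If $P'$ is its Markov operator, then $\dot P=P'-P$.
\item Let $f_{i,u}$ be smooth families with $f_{i,0}=f_i$. Replace each $f_i$ by $f_{i,u}$, where $u$ is uniformly distributed on $[0,\eps]$. Then $\dot P$ is half of the operator in (1), with constant $p_i$. So the factor $\frac12$ found in \cite{BRS} for Pomeau--Manneville maps appears here as well.
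\end{enumerate}

\section{Applications}\label{s:appl}

\subsection{Random perturbations of an arbitrary diffeomorphism}
\begin{example}
Let $F$ be any $C^\infty$ diffeomorphism of $M$. Take $f^0=(F,\dots,F)$ and $p_i=1/N$, where
\[
N>\sup|\det DF|^{-1}\cdot\sup\|DF\|^{d+2r}.
\]
\end{example}
In class (I) the constants $\kappa$ and $\Lambda$ are $C^1$-continuous. So Assumption A holds for all $\omega$ once $j_0$ is large, and Theorem \ref{thm:LR} applies to almost every $f^\omega$. One may take for $F$ the standard map, or a H\'enon map extended from a trapping disc to the sphere. The number $N$ does not depend on the size of the perturbation. For an isometry $N=2$ suffices, for any given $r$. By increasing $N$ one obtains stationary densities of any prescribed finite smoothness.

\begin{remark}
There are simple open conditions for uniqueness. In class (I) the supports are disjoint closed invariant sets of positive volume. So there is only one of them if volume almost every orbit of $f_1$ accumulates at a common point. This is the case when $f_1^0$ is an expanding map, a transitive Anosov diffeomorphism, or a Morse--Smale diffeomorphism with a single sink. The other maps are subject only to Assumption A.
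\end{remark}

\subsection{Random logistic maps}
\begin{example}
Let $f^0_i(x)=\alpha_ix(1-x)$, with arbitrary, possibly equal, parameters $\alpha_i\in(2,4)$. Let $p_i=1/N$. Let $J=[\gamma,1-\gamma]$ with $\gamma>0$ small, so that each $f_i^0$ maps $J$ into its interior. We extend $f_i^0$ from $[0,1]$ to a smooth map of $\RR/2\ZZ$ with values in $(-1,1)$, with $|(f^0_i)'|<4$, and with exactly two critical points, both nondegenerate.
\end{example}

\begin{corollary}
Let $N\ge2\cdot16^r$ and let $j_0$ be large. For almost every $\omega$, the tuple $f^\omega$ has a unique stationary measure on $J$. For every smooth deformation, every choice of stationary measures $\mu_\eps$ on $J$ and every $\phi\in C^\infty$, the function $\eps\mapsto\mu_\eps(\phi)$ has a Taylor expansion of order $r$ at $0$. In particular, linear response holds for $N\ge32$.
\end{corollary}

This applies to the change of parameter $f_{i,\eps}(x)=f_i^\omega(x)+\eps x(1-x)$ on $J$, which is the perturbation for which linear response fails for a single map \cite{BBS}. The corollary follows from Theorem \ref{thm:LR}(3) with $V=J$, once we have checked two points.

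\medskip
\noindent{\bf Verifying Assumption A.}
For large $j_0$ we have $\Lambda<4$, and each point has at most two preimages under each $f_i^\omega$. Hence $\kappa(f^\omega)\le2\Lambda$, and $p_*\kappa(f^\omega)\Lambda^{2r-1}<2\cdot16^r/N\le1$.

\medskip
\noindent{\bf Verifying that exactly one support meets $J$.}
The interval $J$ is invariant, so it carries a stationary measure. If $\supp\mu_a$ meets $J$, then the intersection is closed and invariant. It carries a stationary measure, which must be $\mu_a$. Thus $\supp\mu_a\subset J$. We show that all such supports contain the limit set of the orbit of the critical point $x_*\in J$ of $f_1=f_1^\omega$. As the supports are disjoint, this is enough.

The map $f_1|_J$ has negative Schwarzian derivative. By Singer's theorem \cite[Theorem II.6.1]{MS}, the immediate basin of a periodic orbit which is not hyperbolic repelling contains $x_*$ or an endpoint of $J$. All periodic orbits lie in $[\min\{x_*,f_1^2(x_*)\},f_1(x_*)]$. Since $\gamma$ is small, in the second case the basin contains a fundamental domain of the left branch, and hence a preimage of $x_*$. So there is at most one such orbit, and it attracts $x_*$. Let $F$ be the finite set formed by $x_*$ and this orbit, if it exists. It remains to show that each support $K\subset J$ meets $F$.

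If it does not, then for some integer $b$ the set $K$ lies in the set $Y_b$ of points of $J$ whose $f_1$-orbits stay at distance at least $1/b$ from $F$. By Ma\~n\'e's theorem \cite{Ma}, a compact invariant set of a $C^2$ interval map is uniformly expanding if it contains no critical point and all its periodic points are hyperbolic repelling. Thus $Y_b$ is uniformly expanding. It contains no interval, so by bounded distortion it is porous. Hence, for some $\beta<1$ and all small $\tau$, it is covered by $O(\tau^{-\beta})$ intervals of length $\tau$. The set $Y_b$ depends only on $f_1$, which we now fix.

The orbit of a point of $K$ under $f_2$ and $f_3$ stays in $Y_b$. If it is finite, it provides $v$ distinct points and $e=2v$ relations $f_i(x)=x'$ among them, with $i\in\{2,3\}$. If it is infinite, it provides $v$ distinct points and $e=v-1$ such relations, for every $v$. In either case we can arrange that $e>\beta v$.

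Fix a pattern of relations with $e>\beta v$ and a level $j$, and consider the configurations whose points are more than $10\ell_j$ apart. There are $O(\tau^{-\beta v})$ ways to locate the points in $Y_b$ up to an error $\tau$. For each of them, by (T1) and (T2), every relation confines a separate variable of level $j$ to an interval of length $O(\tau)$. So a configuration exists with probability $O(\tau^{e-\beta v})$ for all small $\tau$, that is, with probability zero. A countable union over $b$, $j$ and the patterns completes the proof.\qed

\section{Appendix}\label{s:app}

\subsection{Preimages with small derivative}
\begin{lemma}\label{lem:crit}
Let $F$ be a $C^3$ circle map. There is a constant $C$ such that for all $y$ and all $u>0$
\[
\sum_{F(x)=y,\ |F'(x)|\le u}|F'(x)|\le C\sqrt u .
\]
\end{lemma}
\begin{proof}
We may assume $u\le\|F'\|_\infty$. Consider the preimages with $u/2<|F'|\le u$. Suppose that three of them lie in an arc of length $b$, so short that a lift of $F$ takes the same value at the three points. By Rolle's theorem both $F'$ and $F''$ vanish somewhere on the arc. Hence $u/2\le\|F'''\|_\infty b^2$. So there are at most $Cu^{-1/2}$ such preimages, and they contribute at most $C\sqrt u$. We apply this to $u,u/2,u/4,\dots$ and sum.
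\end{proof}

\subsection{Growth of Sobolev norms}
\begin{lemma}\label{lem:sob}
There is a constant $C_0$ such that, for every integer $q\ge s_0$, we have $\|P^n\|_{H^q\to H^q}\le C_q(C_0\Lambda^q)^n$ for all $n$. In class (I) we also have $\|P^n\|_{H^{-q}\to H^{-q}}\le C_q(C_0\Lambda_-^q)^n$.
\end{lemma}
\begin{proof}
The operator $P$ is bounded on $H^{s_0}$, by the definition of $\kappa(f)$ and, in class (II), the embedding $H^1\subset C^0$. Let $q>s_0$. The chain rule gives
\[
\|\nabla^q(P\phi)\|\le\sqrt{\kappa(f)}\,\Lambda^{q-s_0}\|\nabla^q\phi\|+C_q\|\phi\|_{H^{q-1/4}} .
\]
In class (II) the terms of lower order are estimated here by the embedding $H^{q-1/4}\subset C^{q-1}$. By interpolation, the last term is at most $\|\nabla^q\phi\|+C_q'\|\phi\|_{H^{s_0}}$. Iteration gives the first bound, with $C_0$ independent of $q$. In class (I) the same argument applies to the transfer operator $P^*$, with the inverse branches in place of the $f_i$. The second bound follows by duality.
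\end{proof}
Boundedness of $P$ on the intermediate Sobolev spaces follows by interpolation.

\subsection{Sums of independent operators}
\begin{lemma}\label{lem:NCK}
Let $W_1,\dots,W_b$ be independent random operators from a Hilbert space of finite dimension $D$ to a separable Hilbert space. Suppose that $\|\sum_cW_c^*W_c\|\le v^2$ and $\|\sum_cW_cW_c^*\|\le v^2$ surely. Then for $t\ge1$
\[
\Big(\EE\Big\|\sum_c(W_c-\EE W_c)\Big\|^t\Big)^{1/t}\le Cv\sqrt{t+\log(2bD)},
\]
where $C$ is an absolute constant.
\end{lemma}
\begin{proof}
By symmetrisation, the left hand side is at most twice the $L^t$ norm of $\|\sum_c\pm W_c\|$, where the signs are independent and fair. Condition on the $W_c$. Their ranges span a space of dimension at most $bD$, so we may regard them as $bD\times D$ matrices. For fixed $d_1\times d_2$ matrices which satisfy the two variance bounds, \cite[Theorem 1.5]{Tr} states that $\|\sum_c\pm W_c\|\ge u$ with probability at most $(d_1+d_2)e^{-u^2/2v^2}$. Integration of this tail bound finishes the proof.
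\end{proof}

\end{document}
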